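\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mech}{\mathcal{M}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}

\title{Expanders in the Convex Hull and the Limits of\\ Private Mean Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine for which bounded domains $K$, in an arbitrary normed space, the
mean can be estimated from a finite sample under approximate differential
privacy. The answer was known for Boolean workloads, where it is finite
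Littlestone dimension, but the real-valued analogue of this condition is not
sufficient even in Hilbert space. In the first part of the paper we show that
there is exactly one obstruction: private estimation is impossible if and only
if the convex hull of $K$ contains expander graphs with arbitrarily short
edges. If it does not, then a mechanism based on random rounding succeeds with
$O(\log(1/\delta)/\eps)$ samples at every fixed accuracy.

In the second part we use the characterization to show that the workloads which
can be answered privately are closed under transposition, tensor products, and
continuous functions. In particular, if the mean is privately estimable, then
so is every moment tensor. The same method characterizes the real-valued
function classes that admit private regression.
\end{abstract}

\section{Introduction}

The error with which a mean can be estimated under differential
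privacy~\cite{DMNS06} depends on the shape of the domain $K$ that contains the
data. This dependence has been studied since the work of Hardt and
Talwar~\cite{HT10}, see e.g.~\cite{NTZ13,BBNS19,ENU20}. For \emph{unbiased}
mechanisms it is well understood. Nikolov and Tang~\cite{NT24} showed that, for
$K\subseteq\R^d$, $p\ge2$, and small $\eps$ and $\delta$, the best $\ell_p$
error is $\Gamma_p(K)/(\eps n)$ up to logarithmic factors. Here $\Gamma_p(K)$
measures the smallest ellipsoid containing $K$, and the bound is attained by
adding Gaussian noise. They also observe that biased mechanisms can be much more
accurate. The gap is in fact unbounded: if $K$ is the standard basis of $\R^d$,
then $\Gamma_2(K)$ has order $\sqrt d$, while a noisy histogram with the small
counts removed needs a number of samples that does not depend on $d$. For
general mechanisms, then, something other than ellipsoids must govern the
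problem.

In this paper we ask which domains allow private mean estimation at all, with a
sample size that does not grow with the dimension. By a \emph{domain} we mean a
countable subset $K$ of the unit ball of a Banach space, and $\conv K$ is the
set of its convex combinations with rational coefficients. Countability only
serves to avoid questions of measurability: the points of a separable set can
be moved to nearby points of a countable dense subset. We write $\mu(P)$ for the
mean of a distribution $P$. A mechanism $\mech$ on $n$ samples has \emph{error}
at most $\alpha$ over $K$ if $\E\|\mech(X)-\mu(P)\|\le\alpha$ for every
distribution $P$ on $K$, where $X\sim P^n$.

\begin{definition}\label{def:estimable}
A domain $K$ is privately estimable if, for all $\alpha,\theta>0$, there are
$n$, $\eps<\infty$, and an $(\eps,\theta/n)$-differentially private mechanism on
$n$ samples with error at most $\alpha$ over $K$.
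\end{definition}

This is a very weak requirement. Some condition like $\delta=o(1/n)$ is needed,
because publishing $k$ randomly chosen records is $(0,k/n)$-differentially
private.

Under pure or concentrated differential privacy, packing arguments show that a
finite sample suffices at every accuracy exactly when $K$ is totally
bounded~\cite{HT10,BS16,BBNS19}. Approximate differential privacy allows much
more. When $K$ is a set of $0/1$ vectors and the norm is $\ell_\infty$, a
sequence of works~\cite{ALMM19,BLM20,BoLM20,GGKM21} showed that the right
condition is finite Littlestone dimension, or, equivalently, online
learnability. Beyond this case the equivalence fails. The unit ball of Hilbert
space is online learnable, but fingerprinting arguments~\cite{BUV14} show that
its mean cannot be estimated privately. Fingerprinting, in turn, looks unrelated
to the Ramsey-type arguments that rule out threshold
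queries~\cite{BNSV15,ALMM19}. This leads to two questions.
\begin{enumerate}
\item Which geometric property of $K$ decides whether it is privately estimable?
\item When $K$ is privately estimable, is there a canonical mechanism for it,
  and what else can be computed privately from data in $K$?
\end{enumerate}

Our answer to the first question is in terms of expansion. A \emph{graph} is a
finite set $V$ with a symmetric probability distribution $w$ on $V\times V$. Its
edges are the pairs of positive weight, and $\pi$ denotes the marginal of $w$.
We call $S\subseteq V$ \emph{$\phi$-expanding}, for $0<\phi\le1$, if
\[
  w(S'\times(V\setminus S'))\ge\phi\,\pi(S')\qquad\text{for all }S'\subseteq S .
\]

\begin{definition}
An $(\alpha,\lambda,\phi)$-expander in a set $C$ is a graph whose vertices are
placed at points of $C$, not necessarily distinct, so that every edge has length
at most $\lambda$, and every set of vertices of diameter at most $\alpha$ is
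$\phi$-expanding. We say that $C$ contains fine expanders if there are
$\alpha,\phi>0$ such that $C$ contains an $(\alpha,\lambda,\phi)$-expander for
every $\lambda>0$.
\end{definition}

For example, the hypercube $\{\pm d^{-1/2}\}^d$ is a
$(1,2/\sqrt d,1/8)$-expander in the Euclidean ball, by Hoeffding's inequality
and the edge isoperimetric inequality. The notion dual to an expander is a
rounding.

\begin{definition}
An $(\alpha,\lambda,\eta)$-rounding of $C$ is a random map $R:C\to C$ such that
$\|R(v)-v\|\le\alpha$ for all $v$, and $\Pr[R(u)\ne R(v)]\le\eta$ whenever
$\|u-v\|\le\lambda$.
\end{definition}

The following theorem is our main result.

\begin{theorem}\label{thm:main}
For every domain $K$, the following are equivalent.
\begin{enumerate}
\item $K$ is privately estimable.
\item $\conv K$ does not contain fine expanders.
\item For all $\alpha,\eta>0$, $\conv K$ has an $(\alpha,\lambda,\eta)$-rounding
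  for some $\lambda>0$.
\item For every $\alpha>0$ there is a constant $c$ such that, for all
  $\eps,\delta\in(0,\frac12]$, some $(\eps,\delta)$-differentially private
  mechanism on at most $c\log(1/\delta)/\eps$ samples has error at most $\alpha$
  over $K$.
\end{enumerate}
\end{theorem}

Conditions 2 and 3 refer to nothing but the metric space $\conv K$. In
particular, they do not mention datasets or which of them are neighbors. This is
the main difficulty in the proof. Two distributions whose means are very close
can have disjoint supports, and then the definition of privacy, with $\delta$
close to $1/n$, does not relate the behavior of a mechanism on one to its
behavior on the other. The theorem shows that fingerprinting and threshold lower
bounds reflect the same obstruction. It also shows that private estimability is
preserved by every uniform homeomorphism between convex hulls, linear or not.

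The lower bound in Theorem~\ref{thm:main} has a finite form.

\begin{theorem}\label{thm:lb}
Suppose that $\conv K$ contains an $(\alpha,\lambda,\phi)$-expander. If an
$(\eps,\delta)$-differentially private mechanism on $n$ samples has error at
most $\alpha\phi/16$ over $K$, and $\delta\le\phi/(32n)$, then
\[
  n+\log^*(e^\eps/\phi)\gtrsim\log^*(\alpha\phi/\lambda).
\]
\end{theorem}

Our upper bound, likewise, depends on $K$ only through the set of triples
$(\alpha,\lambda,\phi)$ for which there is no expander. So we also get a
characterization of the families of finite-dimensional domains whose sample
complexity is uniformly bounded. We stress that the result is qualitative. The
upper and lower bounds on the sample size are far apart, and our mechanisms are
not computationally efficient.

We now turn to the second question. The Gaussian mechanism sees the data only
through their mean, and hides every small change in it. The next theorem shows
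that every privately estimable domain has a mechanism of this kind.

\begin{theorem}\label{thm:meanonly}
Let $K$ be privately estimable, and let $C:=\conv K$. For every $\alpha>0$ there
is a $c>0$ such that, for all $\eps,\delta\in(0,\frac12]$, there is a randomized
map $\alg:C\to C$ with $\E\|\alg(v)-v\|\le\alpha$ for all $v$, and such that
$\alg(u)$ and $\alg(v)$ are $(\eps,\delta)$-indistinguishable whenever
$\|u-v\|\le c\eps^2/\log^2(1/\delta)$.
\end{theorem}

Applied to the empirical mean, $\alg$ is a private mechanism that is accurate on
every large enough dataset. It can equally be applied to any nonlinear statistic
that takes values in $C$ and has small sensitivity in norm.

Our next result is stated for query release. A \emph{workload} is a matrix
$W:Q\times U\to[-1,1]$, where the set of queries $Q$ and the universe $U$ are
countable. Answering it means estimating the mean over the set of columns
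$K_W\subseteq\ell_\infty(Q)$. We call $W$ \emph{private} if $K_W$ is privately
estimable. Every domain has this form, with $Q$ a norming set of linear
functionals.

\begin{theorem}\label{thm:closure}
If $W_1,\ldots,W_k$ are private workloads, then so are
\begin{enumerate}
\item the transpose $W_1^T$;
\item the tensor product $W_1\otimes\cdots\otimes W_k$;
\item the workload with entries $\psi(W_1(q_1,x),\ldots,W_k(q_k,x))$, indexed by
  $(q_1,\ldots,q_k)$ and $x$, provided that the $W_i$ have the same universe and
  $\psi:[-1,1]^k\to[-1,1]$ is continuous.
\end{enumerate}
\end{theorem}

Under pure privacy, the first item is Schauder's theorem that the adjoint of a
compact operator is compact. The second implies that, if the mean of $K$ is
privately estimable, then so is each moment tensor $\E[x^{\otimes k}]$, in the
injective norm. For Boolean workloads such statements follow from the closure
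properties of the Littlestone dimension~\cite{BoLM20,ABMS20}.

Finally, our method applies to regression. Let $F\subseteq[-1,1]^U$ be a
countable class, and, for a distribution $P$ on $U\times[-1,1]$, let
$L_P(h):=\E|h(x)-y|$. We call $F$ \emph{privately learnable} if, for all
$\alpha,\eps>0$, there are $(\eps,\delta)$-differentially private mechanisms, on
$\delta^{-o(1)}$ samples as $\delta\to0$, that output $h:U\to[-1,1]$ with
$\E L_P(h)\le\inf_{f\in F}L_P(f)+\alpha$ for every $P$. Bun, Livni, and
Moran~\cite{BLM20} asked whether their characterization extends to regression.
Jung, Kim, and Tewari~\cite{JKT20} showed that online learnability is necessary,
and Golowich~\cite{Gol21} showed that it is sufficient under a growth condition
on the sequential fat-shattering dimension. For partial concepts and for
infinite label sets it is known not to be sufficient~\cite{MSY26}. We give a
condition that is both necessary and sufficient for regression.

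\begin{theorem}\label{thm:regression}
A class $F$ is privately learnable if and only if it is online learnable and,
for all $\alpha,\eta>0$, there are $\lambda>0$ and a random map
$R:\conv F\to[-1,1]^U$ such that
\begin{equation}\label{eq:pointwise}
  \E|R(v)(x)-v(x)|\le\alpha\ \text{ for all }v,x,\qquad
  \Pr[R(u)\ne R(v)]\le\eta\ \text{ if }\|u-v\|_\infty\le\lambda .
\end{equation}
\end{theorem}

The second condition is again equivalent to the absence of certain expanders, as
we show in Section~\ref{sect:regression}.

Expansion has recently appeared in work of Yu, Deng, and Liu~\cite{YDL26}, who
determine the sample complexity of private PAC learning of binary classes up to
constants; see also~\cite{SC26}. Their results are much sharper quantitatively.
They concern sets of samples, joined when they differ in few \emph{records},
whereas our edges need only be short in the \emph{error norm}. It is this
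difference that yields Theorems~\ref{thm:meanonly} and~\ref{thm:closure}.
Hopkins et al.~\cite{HIK24} showed that replicable mean estimation in $\R^d$ is
equivalent to tiling with low surface area. Their reduction uses product
distributions, for which close means do give statistically close samples. The
equivalence of conditions 2 and 3 in Theorem~\ref{thm:main} is a small-scale
version of the equivalence between uniform local amenability and property~A in
coarse geometry~\cite{BNS13,Ele21}, and our proof of it follows the same lines.

\paragraph{Techniques.}
The step from roundings to mechanisms is sample and aggregate~\cite{NRS07}, used
as in the known reductions from replicability to privacy~\cite{GKM21,BGH23}. The
main new argument is the lower bound. We first show that any private mechanism
on a huge ordered set has nearly the same output distribution on three disjoint
windows, one after another. The proof starts from Ramsey's theorem, as
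in~\cite{ALMM19}, but applies it to inner products of truncated likelihood
ratios. We then lay the ordered set along a random walk on the expander. Because
the edges are short, the mechanism locates the walk accurately. Its output is
essentially a function of the past of the walk, and also a function of the
future, so the Markov property makes it a function of the present vertex that
seldom changes in one step. This gives a sparse cut into small pieces, which an
expander does not have.

\paragraph{Notation.}
Two random variables are $(\eps,\delta)$-indistinguishable if the probability of
any event under each is at most $e^\eps$ times its probability under the other,
plus $\delta$. A mechanism is $(\eps,\delta)$-differentially private if this
holds for its outputs on any two datasets that differ in one record. We write
$\mu(X)$ for the empirical mean of a dataset, $\tv$ for total variation
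distance, $\log^*$ for the iterated logarithm, and $A\lesssim B$ for $A\le cB$
with an absolute constant $c$. We identify a vertex with the point at which it
is placed, and discard vertices with $\pi(v)=0$. In the \emph{lazy walk}
$\omega_1,\omega_2,\ldots$ on a graph, $\omega_1\sim\pi$, and each step stays put
with probability $\frac12$ and otherwise moves from $u$ to $v$ with probability
$w(u,v)/\pi(u)$. Countable sets come with a fixed enumeration. A random
partition of $C$ into cells of diameter at most $\alpha$ defines a rounding, by
sending each point to the first point of its cell.

\section{Rounding Mechanisms}\label{sect:ub}

In this section we construct mechanisms for domains without fine expanders.
Throughout, $K$ is a domain and $C:=\conv K$.

\subsection{Preliminaries on Differential Privacy}

We use the following standard form of the stable histogram~\cite{KKMN09}.

\begin{lemma}\label{lm:majority}
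Let $\eps,\delta,\beta\in(0,1)$ and $m\ge4+4\ln(1/(\beta\delta))/\eps$. There is
an $(\eps,\delta)$-differentially private mechanism that takes $m$ items and
outputs one of them or a fixed default value, with the following property. If
$y_1,\ldots,y_m,y^*$ are jointly distributed and $\Pr[y_i\ne y^*]\le\beta$ for
all $i$, then on input $y_1,\ldots,y_m$ it outputs $y^*$ with probability at
least $1-5\beta$.
\end{lemma}
\begin{proof}
Let $N$ be the largest multiplicity of an item. Output a most frequent item if
$N+\mathrm{Lap}(1/\eps)>\frac m2+1+\ln(1/\delta)/\eps$, and the default
otherwise. If $N>\frac m2+1$ for one of two neighboring inputs, then both have
the same unique most frequent item, and privacy follows from the Laplace
mechanism. If not, both give the default with probability at least $1-\delta$.
By Markov's inequality, at least $3m/4$ items equal $y^*$ with probability at
least $1-4\beta$, and then the test fails with probability at most $\beta$.
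\end{proof}

We also need a lemma of Karwa and Vadhan~\cite[Lemma 6.1]{KV18}.

\begin{lemma}\label{lm:kv}
Let $\mech$ be $(\eps,\delta)$-differentially private on $k$ samples, with
$\eps\le1$, and let $\tv(P,P')\le\eta$. Then the outputs of $\mech$ on $P^k$ and
on $(P')^k$ are $(\eps',4e^{\eps'}k\eta\delta)$-indistinguishable, where
$\eps':=6\eps k\eta$.
\end{lemma}

\subsection{Roundings and Expanders}

We first show that expanders are the only obstacle to rounding.

\begin{lemma}\label{lm:rounding}
If $C$ contains no $(\alpha,\lambda,\phi)$-expander, then it has an
$(\alpha,\lambda,2\phi)$-rounding.
\end{lemma}
\begin{proof}
Let $V\subseteq C$ be finite, and let $w$ be a symmetric distribution on the
pairs of points of $V$ at distance at most $\lambda$. We partition $V$ greedily.
Let $V_i$ be the set of points that remain at step $i$. If $w(V_i\times V_i)=0$,
split $V_i$ into singletons and stop. Otherwise, the normalized restriction of
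$w$ to $V_i\times V_i$ is not an expander, so some $S_i\subseteq V_i$ of
diameter at most $\alpha$ satisfies
$w(S_i\times(V_i\setminus S_i))<\phi\,w(S_i\times V_i)$. Make $S_i$ a cell and
continue. The total weight of the separated pairs is at most
$2\phi\sum_iw(S_i\times V)\le2\phi$.

By the minimax theorem, there is a random partition of $V$ into cells of
diameter at most $\alpha$ that separates each pair at distance at most $\lambda$
with probability at most $2\phi$. Extend it to $C$ by singletons. The partitions
of $C$ form a compact metrizable space, as a closed subset of
$\{0,1\}^{C\times C}$. A weak subsequential limit as $V$ increases to $C$ gives
the rounding.
\end{proof}

Conversely, even a rounding that rarely agrees on nearby points excludes fine
expanders.

\begin{lemma}\label{lm:weak}
Suppose that $C$ has an $(\alpha/4,\lambda_0,\eta)$-rounding $R$ with
$\lambda_0\le\alpha/4$ and $\eta<1$. Then every
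$(\alpha,\lambda,\phi)$-expander in $C$ satisfies
$\lfloor\lambda_0/\lambda\rfloor\le4\phi^{-2}\ln\frac1{1-\eta}$.
\end{lemma}
\begin{proof}
We recall Cheeger's inequality. If a function $f$ on the vertices is supported
on a $\phi$-expanding set, then integrating over the level sets of $f^2$ and
using Cauchy--Schwarz gives
\[
  \phi\|f\|_{L_2(\pi)}^2\le\tfrac12\E_w|f(u)^2-f(v)^2|
  \le\big(\tfrac12\E_w(f(u)-f(v))^2\big)^{1/2}\cdot\sqrt2\,\|f\|_{L_2(\pi)} .
\]
So the transition matrix of the lazy walk, restricted to such a set, has its
spectrum in $[0,1-\phi^2/4]$.

Let $s:=\lfloor\lambda_0/\lambda\rfloor$. Fix $R$, and let $S$ be a set of
vertices on which it is constant. A walk that starts in $S$ spends its first $s$
steps among the vertices within distance $\lambda_0$ of $S$. These form a set of
diameter at most $\alpha/2+2\lambda_0\le\alpha$, which is $\phi$-expanding.
Hence $\Pr[\omega_1,\omega_{s+1}\in S]\le(1-\phi^2/4)^s\pi(S)$. Summing over the
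level sets of $R$, and averaging over $R$, we get
\[
  1-\eta\le\Pr[R(\omega_1)=R(\omega_{s+1})]\le e^{-s\phi^2/4}.\qedhere
\]
\end{proof}

The absence of fine expanders also implies a uniform law of large numbers.

\begin{lemma}\label{lm:sampling}
Suppose that $\E\|\mu(X)-\mu(P)\|>\gamma$ for some distribution $P$ on $C$,
where $X\sim P^k$. Then $C$ contains a $(\gamma/4,2/k,\gamma^2/32)$-expander.
\end{lemma}
\begin{proof}
By symmetrization, there are points $x_i^{+},x_i^{-}\in C$, $i\in[k]$, such that
$\E\|\frac1k\sum_i\sigma_i(x_i^+-x_i^-)\|>\gamma$ for uniformly random signs
$\sigma$. Place the vertex $\sigma$ of the hypercube $\{\pm\}^k$ at
$v_\sigma:=\frac1k\sum_ix_i^{\sigma_i}$. The edges have length at most $2/k$.
For every point $y$ we have
$\E\|v_\sigma-y\|\ge\frac12\E\|v_\sigma-v_{-\sigma}\|>\gamma/2$. By McDiarmid's
inequality, a set $S$ of diameter at most $\gamma/4$ therefore has
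$\pi(S)\le e^{-k\gamma^2/32}$. The edge isoperimetric inequality~\cite{Har64}
states that $w(S\times S^c)\ge\frac1k\pi(S)\log_2(1/\pi(S))$, and this is at
least $\gamma^2\pi(S)/32$.
\end{proof}

\subsection{A Mechanism for General Domains}

Our mechanism rounds the means of many blocks of data with the same random map,
and releases the majority.

\begin{lemma}\label{lm:mechanism}
If $C$ contains no fine expanders, then condition~4 of Theorem~\ref{thm:main}
holds. The mechanism has outputs in $C$, and its guarantees hold over all
of~$C$.
\end{lemma}
\begin{proof}
Let $\alpha\le1$ and $\eta:=\alpha/40$. By Lemma~\ref{lm:rounding}, there is an
$(\alpha/4,\lambda,\eta)$-rounding $R$ with $\lambda\le\alpha/4$. By
Lemma~\ref{lm:sampling}, there is a $k$ such that
$\E\|\mu(X)-\mu(P)\|\le\eta\lambda/2$ for all $P$ on $C$, where $X\sim P^k$.
Split the data into $m$ blocks $X_1,\ldots,X_m$ of size $k$, draw $R$, and run
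Lemma~\ref{lm:majority} on the items $R(\mu(X_i))$, with $\beta:=2\eta$ and a
default value in $C$. For each fixed $R$, a record affects one item, so the
mechanism is $(\eps,\delta)$-differentially private.

Fix $v\in C$ within distance $\lambda/2$ of $\mu(P)$. By Markov's inequality,
$\|\mu(X_i)-v\|\le\lambda$ with probability at least $1-\eta$. Therefore
$\Pr[R(\mu(X_i))\ne R(v)]\le2\eta$, and the output is $R(v)$ with probability at
least $1-10\eta$. The error is at most $\alpha/4+\lambda/2+20\eta\le\alpha$. The
number of samples is $km$, and $k$ does not depend on $\eps$ or $\delta$.
\end{proof}

Combining this mechanism with a second rounding gives one that depends on the
mean alone.

\begin{lemma}\label{lm:meanonly}
If $C$ contains no fine expanders, then the conclusion of
Theorem~\ref{thm:meanonly} holds.
\end{lemma}
\begin{proof}
Fix an $(\alpha/8,\lambda_0,\frac12)$-rounding with $\lambda_0\le\alpha/8$. By
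Lemma~\ref{lm:weak}, there is no $(\alpha/2,\lambda_0\phi^2/4,\phi)$-expander
for any $\phi$. By Lemma~\ref{lm:rounding}, for every $\eta\in(0,1)$ there is an
$(\alpha/2,\lambda_0\eta^2/16,\eta)$-rounding.

Lemma~\ref{lm:mechanism} gives a $(\frac12,\frac\delta8)$-differentially private
mechanism $\mech$ with error at most $\alpha/2$ over $C$, on
$k\le c'\log(1/\delta)$ samples, where $c'$ does not depend on $\delta$. Take
the rounding $R$ above with $\eta:=\eps/(3k)$, and let $P_v$ be the distribution
of $R(v)$. Define $\alg(v)$ to be the output of $\mech$ on $k$ independent
samples from $P_v$. Since $\|\mu(P_v)-v\|\le\alpha/2$, we have
$\E\|\alg(v)-v\|\le\alpha$. If $\|u-v\|\le\lambda_0\eta^2/16$, then
$\tv(P_u,P_v)\le\eta$, and $\alg(u)$ and $\alg(v)$ are
$(\eps,\delta)$-indistinguishable by Lemma~\ref{lm:kv}.
\end{proof}

\section{Private Mechanisms on Ordered Domains}\label{sect:windows}

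In this section we show that a private mechanism on a large ordered set cannot
tell which of three windows its data came from. For sets of integers, $H<H'$
means that every element of $H$ is smaller than every element of $H'$. We write
$\alg[H]$ for the output distribution of $\alg$ on $n$ independent uniform
samples from $H$.

\begin{lemma}\label{lm:windows}
For all $n\ge1$, $\eps\ge0$, and $\eta\in(0,1)$, there is an integer
$r=r(n,\eps,\eta)$, with $\log^*r\lesssim n+\log^*(e^\eps/\eta)$, for which the
following holds. For every $(\eps,\delta)$-differentially private mechanism
$\alg$ on $[r]^n$, there are nonempty subsets $H_1<H_2<H_3$ of $[r]$ such that
the distributions $\alg[H_1],\alg[H_2],\alg[H_3]$ are within total variation
distance $n\delta+\eta$ of each other.
\end{lemma}
\begin{proof}
By permuting the input at random, we may assume that $\alg$ is symmetric. For a
set $I$ of size $n$, let $f_I$ be the density of $\alg(I)$ with respect to a
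common dominating measure. We write $J+i$ for $J\cup\{i\}$. Given a set $J$ of
size $n-1$ and $i_0,i,i'\notin J$, define
\[
  g_i:=\min\{f_{J+i}/f_{J+i_0},\,e^\eps\},\qquad
  G(J;i_0,i,i'):=\int g_i\,g_{i'}\,f_{J+i_0},
\]
with $g_i:=0$ where $f_{J+i_0}=0$. Then $0\le G\le e^\eps$, and privacy gives
\begin{equation}\label{eq:trunc}
  \int|f_{J+i}-g_if_{J+i_0}|=\int(f_{J+i}-e^\eps f_{J+i_0})_+\le\delta .
\end{equation}

Let $\kappa:=\eta^2/(8n^2)$ and $b:=n+\lceil4e^\eps n^3/\eta^2\rceil$. Color each
set $\{s_1<\cdots<s_{n+2}\}\subseteq[r]$ by the $n$ integers
$\lfloor G(J_j;s_j,s_{j+1},s_{j+2})/\kappa\rfloor$, $j\in[n]$, where $J_j$
consists of the other $n-1$ elements. There are at most
$q:=\lceil e^\eps/\kappa+1\rceil^n$ colors. By the theorem of Erd\H{o}s and
Rado~\cite{ER52}, there is a set $H$ of size $6b$ whose subsets of size $n+2$
all have the same color, as soon as $r$ is a tower of height $n+2$ with
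$O(bq\log q)$ on top. This gives the bound on $\log^*r$. Let
$c_j\in[0,e^\eps]$ be $\kappa$ times the $j$-th entry of the common color. Let
$H'$ consist of the second, fourth, sixth, \ldots\ elements of $H$, and split it
into sets $H_1<H_2<H_3$ of size $b$.

We first compare inputs that differ in a single record. Let $J\subseteq H'$ have
size $n-1$. Let $p,p'$ be distributions with disjoint supports in
$H'\setminus J$, such that every point of either support is larger than exactly
$j-1$ elements of $J$. We claim that
\begin{equation}\label{eq:onestep}
  \frac12\int\Big|\sum_i(p_i-p'_i)f_{J+i}\Big|
  \le\delta+\frac12\sqrt{e^\eps(\|p\|_2^2+\|p'\|_2^2)+4\kappa}.
\end{equation}
Let $i_0$ be the element of $H$ just before the smallest point of the two
supports. It does not belong to $H'$, and it too is larger than exactly $j-1$
elements of $J$. So $|G(J;i_0,i,i')-c_j|\le\kappa$ for any two distinct points
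$i,i'$ of the supports. The vector $a:=p-p'$ has $\sum_ia_i=0$ and
$\|a\|_1=2$, and therefore
\[
  \int\Big(\sum_ia_ig_i\Big)^2f_{J+i_0}
  =\sum_{i,i'}a_ia_{i'}\big(G(J;i_0,i,i')-c_j\big)
  \le e^\eps\|a\|_2^2+4\kappa .
\]
Now \eqref{eq:onestep} follows from Cauchy--Schwarz and \eqref{eq:trunc}.

Next take two of the three windows. Let $i_1<\cdots<i_n$ be a uniformly random
subset of size $n$ of the earlier one, and $i'_1<\cdots<i'_n$ an independent
such subset of the later one. Define
$I_j:=\{i_1,\ldots,i_j,i'_{j+1},\ldots,i'_n\}$ for $0\le j\le n$. To compare
$\alg(I_j)$ with $\alg(I_{j-1})$, condition on $J:=I_j\cap I_{j-1}$, and apply
\eqref{eq:onestep} to the conditional distributions $p$ of $i_j$ and $p'$ of
$i'_j$. By convexity, $\E\|p\|_2^2$ can only increase if we condition on all the
$i_l$ with $l\ne j$. Under this conditioning $i_j$ is uniform on a gap. Each set
of size $n-1$ whose gap has size $L\ge1$ occurs with probability
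$L/\binom bn$, and gives $\|p\|_2^2=1/L$. Hence
\[
  \E\|p\|_2^2\le\binom b{n-1}\Big/\binom bn=\frac n{b-n+1},
\]
and the same bound holds for $p'$. By Jensen's inequality,
\[
  \tv(\alg(I_j),\alg(I_{j-1}))
  \le\delta+\frac12\sqrt{\frac{2e^\eps n}{b-n+1}+4\kappa}
  \le\delta+\frac\eta{2n}.
\]
Summing over $j$ gives $\tv(\alg(I_n),\alg(I_0))\le n\delta+\eta/2$. Sampling
from the two windows with replacement, rather than without, adds at most
$n^2/b\le\eta/2$.
\end{proof}

\section{Lower Bound from Expanders}\label{sect:lb}

In this section we use Lemma~\ref{lm:windows} to show that no private mechanism
can locate a random walk on an expander. We will need correlated
sampling~\cite{KT02}: given finitely many distributions $Y(v)$ on a finite set,
there are jointly distributed $h(v)\sim Y(v)$ with
$\Pr[h(u)\ne h(v)]\le2\tv(Y(u),Y(v))$ for all $u,v$.

\begin{lemma}\label{lm:walk}
Let $(V,w)$ be a graph, and let each $v\in V$ carry a distribution $P_v$ on some
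universe. Let $\mech$ be an $(\eps,\delta)$-differentially private mechanism on
$n$ samples from this universe, with $\delta\le\phi/(32n)$, whose output is
always a $\phi$-expanding subset of $V$. Let $r:=r(n,\eps,\phi/32)$, and let
$\omega_1,\ldots,\omega_r$ be the lazy walk. Then there is a nonempty set
$H\subseteq[r]$ with the following property. If $S$ is the output of $\mech$ on
$n$ independent samples from $P_\omega:=\frac1{|H|}\sum_{s\in H}P_{\omega_s}$,
then
\[
  \Pr[\omega_t\notin S]\ge\phi/4\qquad\text{for every }t\in H .
\]
\end{lemma}
\begin{proof}
Define a mechanism $\alg$ on $[r]^n$ as follows. On input $(t_1,\ldots,t_n)$, it
draws the walk $\omega$, draws $z_j\sim P_{\omega_{t_j}}$ independently for each
$j$, and outputs the pair $(\omega,\mech(z_1,\ldots,z_n))$. Since $\omega$ does
not depend on the input, $\alg$ is $(\eps,\delta)$-differentially private. Let
$H_1<H_2<H_3$ be given by Lemma~\ref{lm:windows}, and let $H:=H_2$. Write
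$Y^a_\omega$ for the output distribution of $\mech$ on $n$ independent samples
from $\frac1{|H_a|}\sum_{s\in H_a}P_{\omega_s}$. With $\theta:=\phi/16$, the
lemma says that
\begin{equation}\label{eq:windows}
  \E_\omega\,\tv(Y^a_\omega,Y^b_\omega)\le\theta\qquad\text{for }a,b\in\{1,2,3\}.
\end{equation}

Fix $t\in H$, and define the distributions
\[
  A(v):=\E[Y^1_\omega\mid\omega_t=v],\qquad
  Y(v):=\E[Y^2_\omega\mid\omega_t=v],\qquad
  B(v):=\E[Y^3_\omega\mid\omega_{t+1}=v].
\]
Note that $Y^1_\omega$ depends only on the walk before time $t$, and
$Y^3_\omega$ only on the walk from time $t+1$ on. By the Markov property, their
conditional expectations given $(\omega_t,\omega_{t+1})$ are $A(\omega_t)$ and
$B(\omega_{t+1})$. So \eqref{eq:windows} and the convexity of $\tv$ give
$\E\,\tv(A(\omega_t),B(\omega_{t+1}))\le\theta$. Because the walk is lazy, this
means that
\[
  \E_{v\sim\pi}\tv(A(v),B(v))+\E_{(u,v)\sim w}\tv(A(u),B(v))\le2\theta,
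\]
and so $\E_w\tv(A(u),A(v))\le2\theta$. Conditioning \eqref{eq:windows} on
$\omega_t$ also gives $\E_\pi\tv(A(v),Y(v))\le\theta$. Therefore
$\E_w\tv(Y(u),Y(v))\le4\theta$. By correlated sampling, there are random sets
$h(v)\sim Y(v)$ with
\[
  \Pr[h(u)\ne h(v)]\le8\theta=\phi/2\qquad\text{for }(u,v)\sim w .
\]

Call $v$ good if $v\in h(v)$. For $v\sim\pi$, the pair $(v,h(v))$ is distributed
as $(\omega_t,S)$. So the probability $p$ that $v$ is not good equals
$\Pr[\omega_t\notin S]$. For fixed $h$, partition the good vertices into cells
according to the value of $h$. Each cell is contained in a $\phi$-expanding set,
namely this value. Summing over the cells and averaging over $h$, we see that,
with probability at least $\phi(1-p)$, the vertex $u$ is good and $v$ lies
outside its cell. When this happens, either $h(u)\ne h(v)$ or $v$ is not good.
Hence $\phi(1-p)\le\phi/2+p$, which implies $p\ge\phi/4$.
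\end{proof}

The lower bound for mean estimation now follows quickly.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
For each vertex $v$ of the expander, choose a distribution $P_v$ on $K$ with
mean $v$. Post-process the output $y$ of the mechanism to the set
$S:=\{v:\|v-y\|\le\alpha/2\}$, which is $\phi$-expanding, and apply
Lemma~\ref{lm:walk}. Any two points of the walk are within distance $r\lambda$,
so $\|\mu(P_\omega)-\omega_t\|\le r\lambda$. By Markov's inequality,
\[
  \frac\phi4\le\Pr[\omega_t\notin S]
  \le\frac2\alpha\Big(\frac{\alpha\phi}{16}+r\lambda\Big).
\]
Thus $r(n,\eps,\phi/32)\ge\alpha\phi/(16\lambda)$, and we conclude by the bound
on $\log^*r$ in Lemma~\ref{lm:windows}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:meanonly}]
Suppose that $K$ is privately estimable, and fix $\alpha,\phi>0$. Take a
mechanism with error at most $\alpha\phi/16$ and $\delta=\phi/(32n)$. By
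Theorem~\ref{thm:lb}, there is no $(\alpha,\lambda,\phi)$-expander once
$\lambda$ is small enough. So condition 1 implies condition 2. Conditions 2 and
3 are equivalent by Lemmas~\ref{lm:rounding} and~\ref{lm:weak}. Condition 2
implies condition 4 by Lemma~\ref{lm:mechanism}, and condition 4 implies
condition 1 because $\delta\log(1/\delta)\to0$ as $\delta\to0$.
Theorem~\ref{thm:meanonly} then follows from Lemma~\ref{lm:meanonly}.
\end{proof}

\section{Closure Properties}\label{sect:closure}

In this section we prove Theorem~\ref{thm:closure} by constructing roundings.
All norms are supremum norms.

\subsection{Preliminaries on Online Learnability}

A class $F\subseteq[-1,1]^U$ is \emph{online learnable} if its sequential
fat-shattering dimension is finite at every scale. For $a<b$, an
\emph{$(a,b)$-ladder} of length $r$ consists of $f_1,\ldots,f_r\in F$ and
$x_1,\ldots,x_r\in U$ with $f_i(x_j)\le a$ for $i\le j$, and $f_i(x_j)\ge b$ for
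$i>j$. We use only the following known facts about these notions. The first is
from~\cite[Section 8]{DG22}, see also~\cite[Theorem 8]{JKT20}. The second is
from~\cite{RST15}. The third holds whenever the ordinary fat-shattering
dimension, which is at most the sequential one, is finite at every
scale~\cite{MV03}.

\begin{lemma}\label{lm:online}
Let $F\subseteq[-1,1]^U$.
\begin{enumerate}
\item If, for all $a<b$, the $(a,b)$-ladders have bounded length, then $F$ is
  online learnable.
\item If $F$ is online learnable, then
  $\E\sup_{f\in F}\frac1\ell\sum_{t=1}^\ell\sigma_tf(x_t)\to0$ as
  $\ell\to\infty$. Here the $\sigma_t$ are independent uniform signs, $x_t$ is a
  function of $\sigma_1,\ldots,\sigma_{t-1}$, and the convergence is uniform
  over these functions.
\item If $F$ is online learnable, then for each $\lambda>0$ its covering number
  at scale $\lambda$ in $L_1(\nu)$ is bounded uniformly over distributions $\nu$
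  on $U$.
\end{enumerate}
\end{lemma}

The next lemma is in the spirit of~\cite{ALMM19,JKT20}. We prove it for our weak
notion of privacy.

\begin{lemma}\label{lm:ladders}
If $W$ is private, then its rows and its columns form online learnable classes.
\end{lemma}
\begin{proof}
Reversing both sequences turns a ladder of columns into a ladder of rows, so it
is enough to bound the length of the latter. Fix $a<b$, and take a mechanism
with error at most $(b-a)/8$ and $\delta=1/(8n)$. Suppose that there is an
$(a,b)$-ladder of length $r(n,\eps,\frac18)$, with rows $q_i$ and columns $x_j$.
Identify $j$ with $x_j$, apply Lemma~\ref{lm:windows}, and let $i:=\min H_2$.
The true answer to $q_i$ is at least $b$ on $H_1$, and at most $a$ on $H_2$. So
the estimate of it exceeds $(a+b)/2$ with probability at least $\frac34$ on
$H_1$, and at most $\frac14$ on $H_2$. But the two output distributions are
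within distance $\frac14$ of each other, a contradiction.
\end{proof}

We next show how to minimize a convex function so that the minimizer is stable
in norm. The proof uses the trees of James and Enflo~\cite{Jam72,Enf72}. The
idea of looking for a level at which a rank does not change is
from~\cite{GGKM21,Gol21}.

A \emph{$\gamma$-tree} of height $\ell$ is a complete binary tree of points in
which each internal node is the midpoint of its two children, and these children
are at distance at least $\gamma$. If $F$ is online learnable, then the
$\gamma$-trees in $\conv F$ have bounded height. Indeed, at each internal node
choose $x\in U$, and label the children $u_+,u_-$ so that
$u_+(x)-u_-(x)\ge\gamma/2$. Let $u_\sigma$ be the leaf reached by following
random signs $\sigma$, and $x_t$ the point chosen at the $t$-th node on the way.
Each node is the average of the leaves below it, so
$\E[\sigma_tu_\sigma(x_t)]\ge\gamma/4$ for every $t$. As $u_\sigma\in\conv F$,
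Lemma~\ref{lm:online} bounds $\ell$.

Fix $\gamma$. The \emph{height} of a nonempty convex set $A\subseteq\conv F$ is
the largest height of a $\gamma$-tree in $A$, and a \emph{top point} of $A$ is
the root of such a tallest tree. Any two top points of $A$ are at distance less
than $\gamma$, since otherwise their midpoint would be the root of a taller
tree. If $A\subseteq A'$ have the same height, then the top points of $A$ are
top points of $A'$.

\begin{lemma}\label{lm:minimizer}
Let $F$ be online learnable, and let $\beta,\gamma,\eta>0$. There are
$\lambda>0$ and a random map $z$, from bounded convex functions on $\conv F$ to
points of $\conv F$, such that $L(z(L))\le\inf L+\beta$ for all $L$, and
$\Pr[\|z(L)-z(L')\|\ge\gamma]\le\eta$ whenever $\sup|L-L'|\le\lambda$.
\end{lemma}
\begin{proof}
Let $d$ be the height of $\conv F$, let $N:=\lceil d/\eta\rceil+1$, and let
$\lambda:=\beta/(4N+2)$. Write $A_s(L):=\{v:L(v)\le\inf L+s\lambda\}$. Draw $j$
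uniformly from $[N]$, and let $z(L)$ be the first top point of $A_{4j+2}(L)$. If
$\sup|L-L'|\le\lambda$, then both $A_{4j+2}(L)$ and $A_{4j+2}(L')$ contain
$A_{4j}(L)$ and are contained in $A_{4j+4}(L)$. The last two sets have different
heights for at most $d$ values of $j$. For every other $j$, both $z(L)$ and
$z(L')$ are top points of $A_{4j+4}(L)$.
\end{proof}

\subsection{Transposition}

The next proof follows the game between a generator and a discriminator
in~\cite{BoLM20}, with a rounding in place of a private learner.

\begin{lemma}\label{lm:transpose}
If $W$ is private, then so is $W^T$.
\end{lemma}
\begin{proof}
Let $C$ and $D$ be the convex hulls of the columns and of the rows of $W$. The
entries of $W$ extend to a pairing $\ip qz$ between $D$ and $C$, affine in each
argument, with $\|q-q'\|=\sup_{z\in C}|\ip{q-q'}z|$ and
$\|z-z'\|=\sup_{q\in D}|\ip q{z-z'}|$. By Lemma~\ref{lm:ladders}, the discussion
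above applies to both $C$ and $D$.

Fix $\alpha,\eta>0$. By Theorem~\ref{thm:main}, $C$ has an
$(\alpha/4,\gamma,\eta)$-rounding $R$ for some $\gamma>0$. Take $\lambda$ and
$z$ from Lemma~\ref{lm:minimizer} for $C$, with these $\gamma,\eta$ and with
$\beta:=\alpha/2$. We may assume that $\lambda\le\eta\alpha$. For $q,h\in D$ and
a sign $\sigma$, let $Z_\sigma(q,h):=R(z(L))$, where
$L(\cdot):=-\sigma\ip{q-h}\cdot$, and $R$ and $z$ are independent. Then
\begin{equation}\label{eq:witness}
  \sigma\ip{q-h}{Z_\sigma(q,h)}\ge\sup_{y\in C}\sigma\ip{q-h}y-\alpha,
\end{equation}
and $\Pr[Z_\sigma(q,h)\ne Z_\sigma(q',h)]\le2\eta$ whenever
$\|q-q'\|\le\lambda$.

We round a point $q\in D$ as follows, measuring heights in $D$ by
$\alpha$-trees. Start with $D_1:=D$. In round $t$, let $h_t$ be the first top
point of $D_t$. Using fresh randomness, shared by all $q$, compute
$Z_\pm:=Z_\pm(q,h_t)$ and draw $\tau$ uniformly from $[\alpha,2\alpha]$. If
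$\sigma\ip{q-h_t}{Z_\sigma}<\tau$ for both signs, output $h_t$. Otherwise take
the first sign $\sigma$ for which this fails, and continue with
\[
  D_{t+1}:=\{u\in D_t:\sigma\ip{u-h_t}{Z_\sigma}\ge\alpha\}.
\]
The set $D_{t+1}$ is convex and contains $q$. All its points are at distance at
least $\alpha$ from $h_t$, so none of them is a top point of $D_t$, and its
height is smaller than that of $D_t$. The procedure therefore stops within $d+1$
rounds, where $d$ is the height of $D$. By \eqref{eq:witness}, its output is
within distance $3\alpha$ of $q$.

Let $\|q-q'\|\le\lambda$. If the runs on $q$ and $q'$ have agreed so far, then
they differ in the next round with probability at most
$4\eta+2\lambda/\alpha\le6\eta$. So we have a
$(3\alpha,\lambda,6(d+1)\eta)$-rounding of $D$. Since $d$ does not depend on
$\eta$, condition 3 of Theorem~\ref{thm:main} holds for $W^T$.
\end{proof}

\subsection{Tensor Products}

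For tensor products we construct only a very weak rounding, and rely on
Lemma~\ref{lm:weak}.

\begin{lemma}\label{lm:tensor}
If $W_1$ and $W_2$ are private, then so is $W_1\otimes W_2$.
\end{lemma}
\begin{proof}
We first note that, if $K$ is privately estimable, then so is $K\cup-K$. Write a
record as $\sigma x$, with $x\in K$ and $\sigma$ a sign, and fix $x_0\in K$. Let
$x^{s}:=x$ if $\sigma=s$, and $x^{s}:=x_0$ otherwise. Then
$\E[\sigma x]=\E[x^+]-\E[x^-]+\E[\sigma]x_0$, and the three expectations can be
estimated on disjoint samples, by condition 4 of Theorem~\ref{thm:main} and the
Laplace mechanism.

Fix $\alpha\in(0,1)$. By the above, there is a $\lambda\le\alpha$ such that both
sets $C_i:=\conv(K_{W_i}\cup-K_{W_i})$ have
$(\alpha/2,\lambda,\frac12)$-roundings. A point $T\in\conv K_{W_1\otimes W_2}$
is a matrix
\[
  T(q_1,q_2)=\E[W_1(q_1,x_1)W_2(q_2,x_2)],
\]
for some distribution of $(x_1,x_2)$. Its rows lie in the closure of $C_2$, and
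$\|T(q,\cdot)-T(q',\cdot)\|\le\E|W_1(q,x_1)-W_1(q',x_1)|$. By
Lemmas~\ref{lm:online} and~\ref{lm:ladders}, there is an $m$, independent of
$T$, and a list $N(T)$ of $m$ points of $C_2$, such that each row of $T$ is
within $\lambda/4$ of an entry of $N(T)$, and each entry is within $\lambda/4$
of a row. Increasing $m$ if necessary, the same holds for the columns and $C_1$.

Let $R_1,\ldots,R_m$ be independent copies of the rounding of $C_2$, shared by
all $T$. Independently for each $T$, draw $m$ entries of $N(T)$ uniformly with
replacement, and apply $R_j$ to the $j$-th. This assigns to $T$ a list
$c_1,\ldots,c_m$. Suppose that $T\ne T'$ and $\|T-T'\|\le\lambda/4$. Each entry
of $N(T)$ is within $\lambda$ of an entry of $N(T')$. With probability at least
$(2m^2)^{-m}$, the draws for $T$ are exactly $N(T)$, the draws for $T'$ are the
corresponding nearby entries, and all $m$ roundings agree. In this event $T$ and
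$T'$ get the same list, and every row of $T$ is within $\alpha$ of some $c_j$.
Independently, we assign a list $c'_1,\ldots,c'_m$ for the columns in the same
way.

Given the two lists, partition $Q_2$ according to the values
$(\lfloor c_j(q_2)/\alpha\rfloor)_{j\le m}$, and $Q_1$ according to
$(\lfloor c'_j(q_1)/\alpha\rfloor)_{j\le m}$. Call a matrix a candidate if it is
constant on each block of the product partition, with entries in
$\alpha\mathbb Z\cap[-1,1]$. The number of candidates is at most some
$B=B(m,\alpha)$. If all rows and columns of $T$ are within $\alpha$ of the
lists, then each row and each column varies by at most $3\alpha$ on a class. So
$T$ varies by at most $6\alpha$ on a block, and is within $7\alpha$ of a
candidate.

For each pair of lists, enumerate the candidates by $[B]$, with repetitions.
Draw one uniform index from $[B]$, shared by all $T$, and let $\widehat T$ be
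the candidate it selects for $T$. Label $T$ by $\widehat T$ if
$\|T-\widehat T\|\le8\alpha$, and by $T$ itself otherwise. The labels define a
random partition into cells of diameter at most $16\alpha$. Two points within
$\lambda/4$ of each other share a cell with probability at least
$(2m^2)^{-2m}/B>0$. As $\alpha$ was arbitrary, Lemma~\ref{lm:weak} shows that
there are no fine expanders, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

The first two items of Theorem~\ref{thm:closure} follow from
Lemmas~\ref{lm:transpose} and~\ref{lm:tensor}. For the third, note that privacy
passes to submatrices. If $\psi$ is a monomial, then the workload is a submatrix
of a tensor product of copies of the $W_i$. If $\psi$ is a polynomial, we answer
its monomials on disjoint samples. A continuous $\psi$ is a uniform limit of
polynomials.

\section{Private Regression}\label{sect:regression}

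The same arguments apply to regression, once diameter is replaced by an average
notion of smallness. Let $F\subseteq[-1,1]^U$ and $C:=\conv F$.

\begin{definition}
A pointwise $(\alpha,\lambda,\phi)$-expander in $C$ is a graph placed in $C$,
with edges of length at most $\lambda$, together with a distribution $\nu_v$ on
$U$ for each vertex $v$, such that for every $h:U\to[-1,1]$ the set
\[
  S_h:=\{v:\E_{x\sim\nu_v}|h(x)-v(x)|\le\alpha\}
\]
is $\phi$-expanding. We say that $C$ contains fine pointwise expanders if, for
some $\alpha,\phi>0$, these exist for every $\lambda>0$.
\end{definition}

For the lower bound, we first turn a learner for $F$ into a least squares
learner for $C$. This is the Frank--Wolfe method, with labels resampled as in
agnostic boosting~\cite{KK09}.

\begin{lemma}\label{lm:reg-lb}
If $F$ is privately learnable, then $C$ contains no fine pointwise expanders.
\end{lemma}
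\begin{proof}
Fix $\alpha,\phi\in(0,1]$, let $\beta:=\alpha^2\phi/72$, and let
$\ell:=\lceil\beta^{-1}\ln(1/\beta)\rceil$. Take a $(1,\delta)$-differentially
private learner with excess error $\beta$ on $n$ samples, with $\delta$ so small
that $\delta\le\phi/(32\ell n)$.

Let $P$ be a distribution on $U\times[-1,1]$, and let
$\Phi(h):=\E(h(x)-y)^2$. Start with $h:=0$, and repeat the following $\ell$
times. Take $n$ fresh examples, and replace each label $y$ by a random sign with
mean $(y-h(x))/2$. Run the learner to get $g$, and replace $h$ by
$h':=(1-\beta)h+\beta g$. Each example is used once, so the whole procedure is
$(1,\delta)$-differentially private.

On the relabeled examples, the absolute loss of a function $g$ with values in
$[-1,1]$ is $1-\frac12\E[(y-h)g]$. So, in expectation over the learner,
$\E[(y-h)g]\ge\E[(y-h)f]-2\beta$ for every $f\in F$, and hence for every
$f\in C$. We also have
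\[
  \Phi(h')\le\Phi(h)-2\beta\,\E[(y-h)(g-h)]+4\beta^2,\qquad
  \Phi(h)-\Phi(f)\le2\,\E[(y-h)(f-h)].
\]
Together these give
$\E\Phi(h')-\Phi(f)\le(1-\beta)(\Phi(h)-\Phi(f))+8\beta^2$. Since
$\Phi(0)\le1$, the final $h$ satisfies $\E\Phi(h)\le\Phi(f)+9\beta$ for every
$f\in C$.

Now take a pointwise $(\alpha,\lambda,\phi)$-expander, and let $P_v$ be the
distribution of $(x,v(x))$ for $x\sim\nu_v$. Apply Lemma~\ref{lm:walk} to the
mechanism that outputs $S_h$. Under $P_\omega$ we have
$\Phi(\omega_1)\le r^2\lambda^2$. Moreover, $\Phi(h)$ is the average over
$t\in H$ of $\E_{x\sim\nu_{\omega_t}}(h(x)-\omega_t(x))^2$, and this expectation
exceeds $\alpha^2$ whenever $\omega_t\notin S_h$. Therefore
\[
  \alpha^2\phi/4\le\E\Phi(h)\le9\beta+r^2\lambda^2=\alpha^2\phi/8+r^2\lambda^2 .
\]
As $r$ does not depend on the expander, this bounds $\lambda$ from below.
\end{proof}

The next lemma is the pointwise version of Lemma~\ref{lm:rounding}.

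\begin{lemma}\label{lm:reg-rounding}
If $C$ contains no pointwise $(\alpha,\lambda,\phi)$-expander, then there is a
random map $R:C\to[-1,1]^U$ that satisfies \eqref{eq:pointwise} with
$\eta=2\phi$.
\end{lemma}
\begin{proof}
Fix finite sets $V\subseteq C$ and $U_0\subseteq U$. Restricted to them,
\eqref{eq:pointwise} is a finite system of linear inequalities on the
distribution of $R$. Consider a nonnegative combination of these inequalities.
Its coefficients give weights $w$ on the pairs at distance at most $\lambda$,
which we may take to be symmetric. After normalization, they also give a
distribution $\nu_v$ on $U_0$ for each $v$, which we choose arbitrarily if all
coefficients for $v$ vanish.

Run the greedy procedure from the proof of Lemma~\ref{lm:rounding}, now removing
in each step a subset of some $S_h$, and mapping this subset to $h$. Map the
final singletons to themselves. The resulting map cuts at most a $2\phi$
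fraction of $w$, and has error at most $\alpha$ in $L_1(\nu_v)$ at every $v$. So
it satisfies the combined inequality. By the separating hyperplane theorem, for
every $\xi>0$ some random map satisfies the whole finite system up to an
additive $\xi$.

Extend this map to $C$ arbitrarily, and take a weak subsequential limit in the
compact metrizable space $([-1,1]^U)^C$, as $V$ increases to $C$, $U_0$
increases to $U$, and $\xi\to0$. The inequalities pass to the limit, because
$|R(v)(x)-v(x)|$ is continuous and the event $R(u)\ne R(v)$ is open.
\end{proof}

It remains to construct the learner.

\begin{lemma}\label{lm:reg-ub}
Suppose that $F$ is online learnable, and that for all $\alpha,\eta>0$ there are
$\lambda>0$ and $R$ satisfying \eqref{eq:pointwise}. Then $F$ is privately
learnable, with $O(\log(1/\delta)/\eps)$ samples at every fixed accuracy.
\end{lemma}
\begin{proof}
Fix $\alpha\in(0,\frac13)$. Let $R$ satisfy \eqref{eq:pointwise} with
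$\eta=\alpha$, for pairs at distance at most $\gamma$. Take $\lambda$ and $z$
from Lemma~\ref{lm:minimizer}, with this $\gamma$ and with $\beta=\eta=\alpha$.
Write $L_X$ for the empirical absolute loss on a sample $X$. Both $L_X$ and
$L_P$ are bounded convex functions on $C$. By Lemma~\ref{lm:online}, the
Rademacher complexity of $F$, and hence of $C$, tends to $0$ uniformly over
samples. By symmetrization and contraction, there is a $k$ such that, for every
$P$ and $X\sim P^k$, we have $\sup_C|L_X-L_P|\le\lambda$ with probability at
least $1-\alpha$.

Split the data into blocks $X_1,\ldots,X_m$ of size $k$, draw $z$ and $R$
independently, and run Lemma~\ref{lm:majority} on the items $R(z(L_{X_i}))$,
with the zero function as the default. This is $(\eps,\delta)$-differentially
private. Each item equals $h^*:=R(z(L_P))$ with probability at least
$1-3\alpha$, so the output is $h^*$ with probability at least $1-15\alpha$.
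Since $R$ is independent of $z(L_P)$,
\[
  \E L_P(h^*)\le\E L_P(z(L_P))+\alpha\le\inf_{f\in F}L_P(f)+2\alpha .
\]
The loss is at most $2$, so the expected excess error is at most $32\alpha$.
\end{proof}

Theorem~\ref{thm:regression} follows from Lemmas~\ref{lm:reg-lb},
\ref{lm:reg-rounding}, and~\ref{lm:reg-ub}, together with the result of Jung,
Kim, and Tewari~\cite{JKT20} that privately learnable classes are online
learnable. The three lemmas also show that an online learnable class is
privately learnable if and only if its convex hull contains no fine pointwise
expanders.

\end{document}
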